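\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\Rea}{{\mathbb R}}
\newcommand{\Int}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\ov}{{\rm ov}}
\newcommand{\per}{{\rm per}\,}
\newcommand{\conv}{{\rm conv}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\enp}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Topological Overlap of\\ Matroids and Spherical Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
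\maketitle

\begin{abstract}
Let $c_n=(n+1)!/(n+1)^{n+1}$. It is shown that any continuous map from a representable matroid of rank $n+1$ to $\Rea^n$ has a point covered by at least a $c_n$-fraction of the bases. The same holds, up to $o(1)$ as $q\to\infty$, for the chambers of the building of a Chevalley group of rank $n+1$ over $\FF_q$. The constant is optimal in both cases. The case of the partition matroid gives the sharp colored selection lemma, and contains van der Waerden's inequality for permanents.
\end{abstract}

\section{Introduction}
\label{intro}

Gromov \cite{G10} discovered that a complex with good coboundary expansion cannot be mapped to a Euclidean space of the same dimension without heavy overlap. This connection has driven much of the work on high dimensional expanders. It led to topological expanders of bounded degree \cite{KKL16,EK16}, and bounded degree coboundary expanders have recently been obtained in every dimension \cite{OAI26}. The basic dense examples, studied by Gromov and by Lubotzky, Meshulam and Mozes \cite{LMM16}, are matroidal complexes and spherical buildings. The overlap bounds that expansion gives for them decay superexponentially with the dimension. The purpose of this paper is to find the true constant.

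Let $X$ be a finite pure simplicial complex of dimension $n\geq 1$, identified with its geometric realization. Write $X(k)$ for its set of $k$-faces and $f_k(X)=|X(k)|$. For a continuous map $f:X\to\Rea^n$ and $p\in\Rea^n$, let $\gamma_f(p)$ be the number of closed facets $\sigma\in X(n)$ with $p\in f(\sigma)$.

\begin{definition}
The {\it overlap constant} of $X$ is
$$\ov(X)=\min_f\ \max_{p\in\Rea^n}\ \frac{\gamma_f(p)}{f_n(X)},$$
where the minimum is over all continuous maps $f:X\to\Rea^n$.
\end{definition}

\noindent
Throughout the paper
$$c_n=\frac{(n+1)!}{(n+1)^{n+1}}=e^{-n+O(\log n)} .$$

\noindent
{\bf Remarks:}\\
1. For affine maps of the complete complex, a positive lower bound on the overlap is the first selection lemma of Boros and F\"uredi \cite{BF84} and B\'ar\'any \cite{B82}. Bukh, Matou\v{s}ek and Nivasch \cite{BMN10} showed that its constant is at most $c_n$, and conjectured equality. Gromov \cite{G10} proved the asymptotic lower bound $\frac{2n}{(n+1)(n+1)!}$ for continuous maps. It was slightly improved in \cite{MW14,KMS12}.
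\\
2. The partition matroid $X_{n,m}$ is the join of $n+1$ sets of size $m$. Its overlap is the subject of the colored selection lemma. Here the constant $\frac1{(n+1)!}$ is due to Gromov, see also Karasev \cite{K12}. For affine maps Jiang \cite{J14} raised it to $\frac{2n}{(n+1)(n+1)!}$.
\\
3. It is shown in \cite{LMM16} that $\ov(X)\geq\delta(n)>0$ for basis-transitive matroids and spherical buildings. See \cite{DD23} for further bounds on the expansion of buildings. It is also conjectured in \cite{LMM16} that the top coboundary expansion constant of the building $A_{n+1}(\FF_q)$ of subspaces of $\FF_q^{n+2}$ tends to $1$ as $q\to\infty$. That is, thick buildings should expand as well as complete complexes. Wild \cite{W22} disproved this for $n\geq2$: the constant is at most $(n+1)/2^n+o(1)$.
\medskip

We identify a matroid with its complex of independent sets. Our first result needs no symmetry and has no error term.

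\begin{theorem}
\label{matroid}
If $M$ is a matroid of rank $n+1$ that is representable over some field, then $\ov(M)\geq c_n$.
\end{theorem}

The second result shows that the conjecture of \cite{LMM16} becomes true when expansion is replaced by overlap. Let $\Delta(\Phi,q)$ be the building of the Chevalley group over $\FF_q$ with root system $\Phi$.

\begin{theorem}
\label{building}
Let $\Phi$ have rank $n+1$ and let $\lambda=n(|\Phi|+n+1)\,q^{-1/(n+1)}$. If $\lambda<1$ then
$$\ov(\Delta(\Phi,q))\geq(1-\lambda)^{n+1}(1-q^{-1})^{n+1}c_n .$$
Furthermore, $\lim_{q\to\infty}\ov(\Delta(\Phi,q))=c_n$.
\end{theorem}

The constant in Theorem \ref{matroid} is asymptotically attained, even by affine maps, whenever no element lies in more than an $o(1)$ fraction of the bases (Claim \ref{upper}). In particular $\ov(X_{n,m})\to c_n$ as $m\to\infty$. The statement for $X_{n,m}$ implies the theorem of Egorychev and Falikman on permanents (Section \ref{perm}). For the uniform matroid, Theorem \ref{matroid} is the bound conjectured in \cite{BMN10}.

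The proofs do not use expansion. We realize the facets of $X$ as points of an algebraic variety of dimension $n+1$. If a set of facets has density less than $c_n$, a dimension count gives a nonzero polynomial that vanishes to high order at the corresponding points. Products of such polynomials are then used to fill cycles in $X$ while avoiding these facets. The inductive filling has the same form as in \cite{G10,LMM16}. Vanishing to high order is the method of multiplicities, see e.g.\ \cite{DKSS13}. The way it is combined with a vanishing of cohomology was suggested by the use of Nadel's theorem for adjoint linear series \cite[Chapters 9, 10]{L04}, although that theorem is not needed here.

Section \ref{general} contains the topological part of the argument. Theorems \ref{matroid} and \ref{building} are derived from it in Section \ref{examples}. Applications to point selection and to permanents are given in Section \ref{appl}, and some open problems in Section \ref{conc}.

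\section{A Lower Bound on Overlap}
\label{general}

Chains and cochains have coefficients in a field $\FF$. Let $\tilde C^*(X)$ be the augmented cochain complex of $X$. Fix orientations, and let $1_S$ be the indicator cochain of a face $S$, so that $1_\emptyset$ spans $\tilde C^{-1}(X)$. Let $R$ be a commutative $\FF$-algebra without zero divisors, and let $G_1,\ldots,G_L$ be nonzero elements of $R$. For $\alpha\in\Int_{\geq0}^L$ write $|\alpha|=\sum_i\alpha_i$ and $G^\alpha=\prod_iG_i^{\alpha_i}$.

\begin{definition}
A {\it tower of height $N$} for $X$ and $G_1,\ldots,G_L$ consists of a complex of $R$-modules
$$\CR:\qquad R=\CR^{-1}\stackrel{d}{\longrightarrow}\CR^0\stackrel{d}{\longrightarrow}\cdots\stackrel{d}{\longrightarrow}\CR^n,$$
an $\FF$-linear cochain map $\iota:\tilde C^*(X)\to\CR$ with $\iota(1_\emptyset)=1$, and $\FF$-linear subcomplexes $E_0,\ldots,E_N$ of $\CR$, such that:
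\begin{enumerate}
\item[(T1)] The image of $\iota$ is contained in $E_0$.
\item[(T2)] $G_iE_k\subset E_{k+1}$ for all $i$ and all $k<N$.
\item[(T3)] $H^j(E_k)=0$ for all $k$ and all $-1\leq j<n$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{core}
Let $Y\subset\Rea^n$ be an $n$-simplex, let $f:X\to Y$ be continuous, and let $O_1,\ldots,O_L$ be an open cover of $Y$. For any tower of height $N\geq1$ there exist a face $S$ of $X$, a point $p\in f(S)$ and $\alpha\in\Int_{\geq0}^L$ such that
\begin{enumerate}
\item[(i)] $N-2L\leq|\alpha|\leq N$,
\item[(ii)] $p\in O_i$ whenever $\alpha_i>0$,
\item[(iii)] $G^\alpha\iota(1_S)\neq0$.
\end{enumerate}
\end{proposition}

Let $\chi_1,\ldots,\chi_L$ be a partition of unity on $Y$, with $\chi_i=0$ outside $O_i$. Choose a triangulation $T$ of $Y$ so fine that each $\chi_i$ varies by less than $1/N$ on the closed star of any vertex. For a nonempty $\tau\in T$, let $Y_\tau$ be the union of the closed stars of the vertices of $\tau$, and let
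$$\alpha_i(\tau)=\big\lfloor N\min_{Y_\tau}\chi_i\big\rfloor,\qquad G_\tau=G^{\alpha(\tau)},\qquad E_\tau=E_{|\alpha(\tau)|}.$$
For $y\in\tau$ we have $N\chi_i(y)-2\leq\alpha_i(\tau)\leq N\chi_i(y)$, so $\alpha(\tau)$ satisfies (i). If $\alpha_i(\tau)>0$ then $Y_\tau\subset O_i$.

If $\tau'\subset\tau$ then $\alpha(\tau')\geq\alpha(\tau)$ coordinatewise. Thus $G_{\tau'}/G_\tau$ is a monomial in the $G_i$, and by (T2) multiplication by it is a cochain map $E_\tau\to E_{\tau'}$. By (T1) and (T2), $G_\tau\iota$ takes values in $E_\tau$.

\begin{claim}
\label{fill}
There is an augmentation preserving chain map $z:C_*(T)\to C_*(X)$ such that a face $S$ appears in $z(\tau)$ only if $G_\tau\iota(1_S)\neq0$.
\end{claim}

\pf Choose an $\FF$-linear functional $\varepsilon$ on the field of fractions of $R$ with $\varepsilon(1)=1$. For a $j$-simplex $\tau\in T$ write $\partial\tau=\sum_i(-1)^i\tau_i$. By induction on $j$ we construct linear functionals $\psi_\tau$ on $E_\tau^j$ such that
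\begin{equation}
\label{psi}
\psi_\tau(d\xi)=\rho_\tau(\xi)\qquad\mbox{for all }\xi\in E_\tau^{j-1},
\end{equation}
where
$$
\rho_\tau(\xi)=\begin{cases}\varepsilon(\xi/G_\tau)& j=0,\\[1mm]
\sum_i(-1)^i\psi_{\tau_i}\big((G_{\tau_i}/G_\tau)\,\xi\big)& j\geq1.\end{cases}
$$
If $j\geq1$ and $\eta\in E_\tau^{j-2}$, then by induction
$$\rho_\tau(d\eta)=\sum_i(-1)^i\rho_{\tau_i}\big((G_{\tau_i}/G_\tau)\,\eta\big)=0.$$
Indeed, for $j=1$ the two terms are $\pm\varepsilon(\eta/G_\tau)$. For $j\geq2$ each face $\tau'$ of codimension $2$ contributes $\psi_{\tau'}((G_{\tau'}/G_\tau)\eta)$ twice, with opposite signs. As $j-1<n$, it follows from (T3) that $\rho_\tau$ vanishes on the kernel of $d$ in $E_\tau^{j-1}$. (For $j=0$ this kernel is zero.) Therefore $\psi_\tau$ exists.

Define $z(\tau)\in C_j(X)$ by $\beta(z(\tau))=\psi_\tau(G_\tau\iota\beta)$ for all $\beta\in C^j(X)$. Substituting $\xi=G_\tau\iota\beta$ in (\ref{psi}), with $\beta\in\tilde C^{j-1}(X)$, gives $\partial z(\tau)=z(\partial\tau)$ for $j\geq1$. For $j=0$ it shows that the coefficients of $z(\tau)$ sum to $\varepsilon(1)=1$. Finally, the coefficient of $S$ in $z(\tau)$ is $\psi_\tau(G_\tau\iota(1_S))$.
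\enp

\noindent
{\bf Proof of Proposition \ref{core}.}
Let $f':X'\to T$ be a simplicial approximation of $f$ on a subdivision $X'$ of $X$, and let ${\rm sd}:C_*(X)\to C_*(X')$ be the subdivision map. Then $\theta=f'_\#\circ{\rm sd}\circ z$ is an augmentation preserving chain map from $C_*(T)$ to itself. As $Y$ is contractible, the Hopf trace formula gives $\sum_j(-1)^j{\rm tr}\,\theta_j=1$. Hence some $\tau\in T$ appears in $\theta(\tau)$.

It follows that there are a face $S$ appearing in $z(\tau)$ and a point $x\in S$ such that $f'(x)$ is in the relative interior of $\tau$. Let $p=f(x)$. The smallest simplex of $T$ containing $p$ contains $f'(x)$, and hence contains $\tau$. Thus $p\in Y_\tau$, and $S$, $p$, $\alpha(\tau)$ are as required.
\enp

\section{Matroids and Buildings}
\label{examples}

\subsection{Representable Matroids}

We prove a weighted form of Theorem \ref{matroid}, in which the weights may depend on the covered point. For $a\in\Rea_{>0}^V$ and $\sigma\subset V$, let $a^\sigma=\prod_{v\in\sigma}a_v$.

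\begin{theorem}
\label{weighted}
Let $M$ be a representable matroid of rank $n+1$ on $V$, and let $Y\subset\Rea^n$ be an $n$-simplex. For any continuous maps $f:M\to Y$ and $a:Y\to\Rea_{>0}^V$ there is a point $p\in Y$ such that
\begin{equation}
\label{wineq}
\sum_{\{\sigma\in M(n)\,:\,p\in f(\sigma)\}}a(p)^\sigma\ \geq\ c_n\sum_{\sigma\in M(n)}a(p)^\sigma .
\end{equation}
\end{theorem}

Let $M$ be represented by linear forms $l_v$ on $\FF^{n+1}$. Extending $\FF$, we may assume that it is infinite. Let $R$ be the ring of polynomials on $\FF^{n+1}$ and let $y_v=l_v+\kappa_v$. The constants $\kappa_v\in\FF$ are chosen so that, for each circuit, they do not satisfy the linear relation that the $l_v$ satisfy on this circuit. Then:
\begin{enumerate}
\item[(a)] If $A\subset V$ is dependent, then $1$ is a linear combination of $\{y_v:v\in A\}$.
\item[(b)] If $A$ is independent, then $\{y_v:v\in A\}$ is part of a system of affine coordinates, and these functions have a common zero at which no other $y_u$ vanishes.
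\end{enumerate}
Fix an integer $r\geq1$. For $S\in M$ let $R_S=R/(y_v^r:v\in S)$, and let $\CR^j=\bigoplus_{S\in M(j)}R_S$. The differential is formed from the projections $R_S\to R_{S\cup\{u\}}$ with the usual signs. Let $\iota(1_S)=1\in R_S$.

Let $0\leq b<r$. For $e\in\{0,\ldots,r-1\}^V$ write $y^e=\prod_vy_v^{e_v}$ and
$$V_+(e)=\{v:e_v>b\},\qquad V_-(e)=\{v:e_v<b\}.$$
We regard $y^e$ as a formal monomial of degree $|e|=\sum_ve_v$. It is {\it admissible} for $S$ if $V_+(e)\subset S$, and {\it basic} for $S$ if in addition $S\cup V_-(e)$ is independent. Let $E(b)_S\subset R_S$ be the span of the admissible monomials. These spaces form a subcomplex $E(b)$ of $\CR$. The space $P(b)=E(b)_\emptyset\subset R$ does not depend on $r$, and
\begin{equation}
\label{mult}
P(b')E(b)\subset E(b+b')\qquad\mbox{if }b+b'<r.
\end{equation}
For $S=\emptyset$ the next claim is the familiar partial fraction expansion for an arrangement, compare \cite{PS06}.

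\begin{claim}
\label{basis}
The basic monomials form a basis of $E(b)_S$. An admissible monomial that is not basic is a linear combination of basic monomials of larger degree.
\end{claim}

\pf If $y^e$ is admissible but not basic, then by (a) it is a linear combination of the monomials $y_vy^e$, $v\in S\cup V_-(e)$. Each of these is admissible or vanishes in $R_S$. The degrees of admissible monomials are bounded, so repeating this step proves the second assertion.

Suppose that a nontrivial combination of basic monomials lies in the ideal $(y_v^r:v\in S)$. Let $y^e$ be one of least degree among those that occur, and let $A=S\cup V_-(e)$. Expand in affine coordinates that include $\{y_v:v\in A\}$ and are centered at the point given by (b). For $u\notin A$ we have $e_u=b$, while $e'_u\leq b$ for any $y^{e'}$ that occurs. Hence
$$\sum_{v\in A}e'_v\geq\sum_{v\in A}e_v,$$
and equality forces $e'=e$ outside $A$. It follows that $y^e$ is the only term whose expansion involves $\prod_{v\in A}y_v^{e_v}$, and its coefficient there is nonzero. But this monomial does not appear in any element of the ideal, a contradiction.
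\enp

\begin{claim}
\label{exact}
$H^j(E(b))=0$ for $j<n$. Furthermore, an element of $E(b)_S$ that vanishes in $R_\sigma$ for all bases $\sigma\supset S$ is zero.
\end{claim}

\pf Filter $E(b)$ by the spans of the basic monomials of degree at least $k$. By Claim \ref{basis} these are subcomplexes, and the associated graded complex is a direct sum over $e$. The summand of $e$ has one generator for each $S$ in
$$\{S:\ V_+(e)\subset S,\ \ S\cup V_-(e)\in M\},$$
and its differential is the simplicial coboundary. If $u\in V_-(e)$, this family is closed under adding and removing $u$, so the summand is acyclic. If $V_-(e)=\emptyset$, the summand is either zero or a shift of the augmented cochain complex of the link of $V_+(e)$. This link is a matroid, so its reduced cohomology is concentrated in the top dimension \cite{Bj92}, which corresponds to $j=n$. This proves the first assertion.

Given a nonzero element of $E(b)_S$, choose a basic monomial $y^e$ of least degree in its expansion, and a basis $\sigma\supset S\cup V_-(e)$ of $M$. Then $y^e$ is basic for $\sigma$. By Claim \ref{basis} its coefficient is unchanged when we pass to $E(b)_\sigma$.
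\enp

Let $\sigma\in M(n)$, $a\in\Rea_{>0}^V$ and $0\neq G\in R$. Expand $G$ in the coordinates $\{y_v:v\in\sigma\}$, and let $\nu_{\sigma,a}(G)$ be the minimum of the weighted average
$$\frac{\sum_{v\in\sigma}e_v/a_v}{\sum_{v\in\sigma}1/a_v}$$
over the monomials $\prod_{v\in\sigma}y_v^{e_v}$ that appear. This function is additive on products and continuous in $a$. If $\nu_{\sigma,a}(G)>r-1$ then $G$ vanishes in $R_\sigma$. The constant $c_n$ enters in the following count.

\begin{claim}
\label{count}
Let $Z\subset M(n)$ satisfy $\sum_{\sigma\in Z}a^\sigma<c_n\sum_{\sigma\in M(n)}a^\sigma$. Then for large $b$ there is a nonzero $G\in P(b)$ such that $\nu_{\sigma,a}(G)>b$ for all $\sigma\in Z$.
\end{claim}

\pf After scaling we may assume that $a_v\leq1$ for all $v$. Consider the span of the monomials that are basic for $\emptyset$ and satisfy $e_v\geq b(1-a_v)$ for all $v$. By Claim \ref{basis} its dimension is
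$$\sum_{S\in M}\prod_{v\in S}\lfloor ba_v\rfloor=(1+o(1))\,b^{n+1}\sum_{\sigma\in M(n)}a^\sigma .$$
When an element $G$ of this span is expanded in the coordinates of $\sigma$, all exponents again satisfy $e_v\geq b(1-a_v)$. Thus $\nu_{\sigma,a}(G)>b$ amounts to one linear condition for each lattice point of the simplex
$$\Big\{e\in\Rea^\sigma:\ e_v\geq b(1-a_v)\mbox{ for all }v\in\sigma,\quad\sum_{v\in\sigma}\frac{e_v-b}{a_v}\leq0\Big\}.$$
Its orthogonal edges have lengths $(n+1)ba_v$, so it contains $(1+o(1))b^{n+1}a^\sigma/c_n$ lattice points. For large $b$ there are fewer conditions than unknowns.
\enp

\noindent
{\bf Proof of Theorem \ref{weighted}.}
Let $Z_p=\{\sigma\in M(n):p\in f(\sigma)\}$, and suppose that (\ref{wineq}) fails for all $p\in Y$. Apply Claim \ref{count} to each $Z_p$ and $a(p)$. The sets $f(\sigma)$ are closed, so $Z_{p'}\subset Z_p$ for $p'$ near $p$. By continuity and compactness we obtain an open cover $O_1,\ldots,O_L$ of $Y$, nonzero polynomials $G_i\in P(b_i)$ and $\delta>0$ such that
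\begin{equation}
\label{margin}
\nu_{\sigma,a(p)}(G_i)>b_i+\delta\qquad\mbox{for all }p\in O_i\mbox{ and }\sigma\in Z_p .
\end{equation}
Multiplying $G_i$ by $\prod_{v\in V}y_v$ increases both $b_i$ and the left side of (\ref{margin}) by $1$. We may therefore assume that all $b_i$ are equal to $b$.

Choose $N$ with $(N-2L)(b+\delta)>Nb$, and let $r=Nb+1$. By (\ref{mult}) and Claim \ref{exact}, the complexes $E_k=E(kb)$ form a tower of height $N$. Let $S$, $p$, $\alpha$ be given by Proposition \ref{core}. Any basis $\sigma\supset S$ belongs to $Z_p$, so by (i), (ii) and (\ref{margin})
$$\nu_{\sigma,a(p)}(G^\alpha)>(N-2L)(b+\delta)>r-1 .$$
Thus $G^\alpha$ vanishes in $R_\sigma$ for all bases $\sigma\supset S$. By Claim \ref{exact} it vanishes in $R_S$, contradicting (iii).
\enp

Theorem \ref{matroid} is the case $a\equiv(1,\ldots,1)$.

\medskip
\noindent
{\bf Example:} Let $M$ consist of the linearly independent sets of at most $n+1$ nonzero vectors in $\FF_q^{n+2}$. A generic projection represents $M$ over an extension of $\FF_q$. Sending a set to its span maps the barycentric subdivision of $M$ onto $A_{n+1}(\FF_q)$. The image of a basis consists of $(n+1)!$ chambers, and all chambers occur equally often. Theorem \ref{matroid} therefore gives, for every $q$,
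$$\ov(A_{n+1}(\FF_q))\geq\frac{c_n}{(n+1)!}=\frac1{(n+1)^{n+1}}.$$
For large $q$ we next remove the factor $(n+1)!$.

\subsection{Spherical Buildings}

We refer to \cite{C72} for Chevalley groups. Let $\FF=\overline{\FF}_q$, and let $\bG$ be the adjoint Chevalley group of $\Phi$ over $\FF$. We realize it by matrices of size $m=|\Phi|+n+1$ through its action on a Chevalley basis. Let $F$ be the map that raises matrix entries to the power $q$. Let $x_0(t),\ldots,x_n(t)$ be the simple root subgroups, $\bU$ the unipotent group of the positive roots, and $U=\bU(\FF_q)$.

The coefficient of $t^k$ in $x_i(t)$ is an integer matrix that raises heights by $k$. Consequently:
\begin{enumerate}
\item[($*$)] The entries of any product $x_{i_1}(s_1)\cdots x_{i_l}(s_l)$ are polynomials of total degree less than $m$ in $s_1,\ldots,s_l$.
\end{enumerate}
For $I\subset\{0,\ldots,n\}$, let $\bP_I$ be the parabolic subgroup generated by the negative Borel subgroup and the $x_j$ with $j\notin I$. The faces of type $I$ of $\Delta=\Delta(\Phi,q)$ are the $F$-fixed points of $\bG/\bP_I$. We orient faces by the order of their types, and regard $U$ as a set of chambers. If $d_0,\ldots,d_n$ are the degrees of the Weyl group, then $|U|=\prod_iq^{d_i-1}$ and $f_n(\Delta)=\prod_i\frac{q^{d_i}-1}{q-1}$. Hence
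\begin{equation}
\label{bigcell}
|U|\geq(1-q^{-1})^{n+1}f_n(\Delta).
\end{equation}
We assume that $\lambda=mnq^{-1/(n+1)}<1$. In particular $q\geq4$.

The role of the arrangement is now played by an affine piece of a Deligne--Lusztig variety \cite{DL76}. Let $g=g(t)=x_0(t_0)\cdots x_n(t_n)$ and
$$W=\{(u,t)\in\bU\times\FF^{n+1}:\ F(u)=u\,g(t)\},\qquad R=\FF[W].$$

\begin{claim}
\label{cover}
The ring $R$ has no zero divisors, and is a free $\FF[t_0,\ldots,t_n]$-module of rank $|U|$. The points of $W$ over $t=0$ are the elements of $U$, and $t_0,\ldots,t_n$ are local coordinates at each of them.
\end{claim}

\pf The projection $W\to\FF^{n+1}$ is a pullback of the Lang map $u\mapsto u^{-1}F(u)$. It is therefore a finite \'etale Galois cover with group $U$. This gives the last assertion. It also shows that $R$ is a projective $\FF[t]$-module of rank $|U|$, which is free by the Quillen--Suslin theorem.

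As $W$ is smooth, it remains to show that it is connected. Let $U'<U$ be generated by the root subgroups of the non-simple positive roots. For $q\geq4$ this is the commutator subgroup of $U$ \cite[Lemma 7]{H74}. The quotient $W/U'$ is the cover $\{z_i^q-z_i=t_i,\ 0\leq i\leq n\}$, which is connected. Hence the stabilizer $\Gamma<U$ of a component of $W$ satisfies $\Gamma U'=U$. Since $U$ is nilpotent, $\Gamma=U$.
\enp

Fix a basis $\{\omega_\beta\}$ of $R$ over $\FF[t]$, and let $a_i=q^{-i/(n+1)}$. For a real parameter $Q>0$ let
$$R_I=R\big/\big(t_i^{\lfloor Qa_i\rfloor+1}:i\in I\big),\qquad\CR^j=\bigoplus_{|I|=j+1}R_I,$$
with the differential formed from the projections, as before. For $s\geq0$, let $E(s)_I\subset R_I$ be spanned by the elements $t^e\omega_\beta$ with
$$e_i\leq Qa_i\ \mbox{ for }i\in I,\qquad e_j\leq sa_j\ \mbox{ for }j\notin I.$$
The complex $E(s)$ is a direct sum of $|U|$ copies of the tensor product of the two-term complexes
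$$\FF[t_i]_{\leq sa_i}\longrightarrow\FF[t_i]\big/\big(t_i^{\lfloor Qa_i\rfloor+1}\big),\qquad0\leq i\leq n.$$
For $s\leq Q$ these maps are injective. Therefore
\begin{equation}
\label{bexact}
H^j(E(s))=0\ \mbox{ for }j<n,\qquad\mbox{and }\ E(s)_I\to R_{\{0,\ldots,n\}}\ \mbox{ is injective}\qquad(s\leq Q).
\end{equation}
Let $P(s)=E(s)_\emptyset\subset R$. Expanding the products $\omega_\beta\omega_{\beta'}$ in the basis, we find a constant $C$, independent of $Q,s,s'$, such that
\begin{equation}
\label{bmult}
P(s')E(s)\subset E(s+s'+C).
\end{equation}

Let $W_I\subset W$ be defined by $t_i=0$, $i\in I$. On $W_I$ we have $g(t)\in\bP_I$, so $u\bP_I$ is fixed by $F$. Thus $W_I$ is a disjoint union of open and closed subsets, some possibly empty, indexed by the faces $S$ of type $I$. The indicator function of the subset of $S$ lifts uniquely to an idempotent $\epsilon_S\in R_I$. The projection to $R_{I\cup\{i\}}$ takes $\epsilon_S$ to the sum of the $\epsilon_{S'}$ over the faces $S'\supset S$ of type $I\cup\{i\}$. Hence $\iota(1_S)=\epsilon_S$ defines a cochain map $\tilde C^*(\Delta)\to\CR$ with $\iota(1_\emptyset)=1$.

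The thickness of the building is used in the following estimate.

\begin{claim}
\label{idem}
If $C$ is sufficiently large, then $\epsilon_S\in E(\lambda Q+C)$ for all $S$ and all $Q$.
\end{claim}

\pf Let $S$ have type $I$, and let $J$ be the complement of $I$. All products over indices are taken in increasing order. Let
$$g_J=\prod_{j\in J}x_j(t_j),\qquad B_i=\prod_{j\in J,\ j<i}x_j(t_j),\qquad A_k=g_JF(g_J)\cdots F^{k-1}(g_J),$$
with $A_0=1$. Then $\delta=gg_J^{-1}=\prod_{i\in I}B_ix_i(t_i)B_i^{-1}$. The product
$$\zeta=\prod_{k\geq0}A_kF^k(\delta)A_k^{-1}$$
converges in the ring of power series in $(t_i)_{i\in I}$ over $\FF[t_j:j\in J]$, and $\zeta\equiv1$ modulo $(t_i:i\in I)$. As $g_JF(A_k)=A_{k+1}$, we have $\zeta=\delta g_JF(\zeta)g_J^{-1}=gF(\zeta)g_J^{-1}$. Therefore, in $\bU(R_I)$,
$$F(u\zeta)=ugF(\zeta)=(u\zeta)\,g_J .$$
So the substitution $u\mapsto u\zeta$, $t_j\mapsto t_j$ $(j\in J)$ defines a ring homomorphism $\FF[W_I]\to R_I$, which is a section of the reduction map. It takes idempotents to their lifts. Thus $\epsilon_S$ is a polynomial, independent of $Q$, in the $t_j$ and the entries of $u\zeta$. In other words, it is a fixed finite sum of terms, each an element of $R$ times a product of entries of $\zeta$.

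The matrix $\zeta$ is a product of factors $D\,x_i(t_i^{q^k})\,D^{-1}$, where $i\in I$ and $D=A_kF^k(B_i)$. Such a factor equals $1$ when $t_i=0$, so each nonconstant monomial in its entries is divisible by $t_i^{q^k}$. By ($*$), the degree of this monomial in $t_j$, $j\in J$, is at most $mq^k$ if $j<i$, and at most $mq^{k-1}$ if $j>i$. Hence its exponent vector satisfies
\begin{equation}
\label{slope}
e_j\leq m\sum_{i\in I,\ i>j}e_i+\frac mq\sum_{i\in I,\ i<j}e_i\qquad\mbox{for all }j\in J .
\end{equation}
These inequalities are preserved under multiplication, so they hold for all monomials in products of entries of $\zeta$.

A monomial that survives in $R_I$ has $e_i\leq Qa_i$ for all $i\in I$. By the choice of the weights, $a_i\leq q^{-1/(n+1)}a_j$ for $i>j$, and $a_i/q\leq q^{-1/(n+1)}a_j$ for $i<j$. So (\ref{slope}) gives $e_j\leq\lambda Qa_j$. The finitely many elements of $R$ that multiply these monomials all lie in $P(C)$ if $C$ is large.
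\enp

\noindent
{\bf Proof of Theorem \ref{building}.}
Let $f$ map $\Delta$ into an $n$-simplex $Y\subset\Rea^n$, and let $Z_p\subset U$ be the set of chambers in $U$ whose image contains $p$. By (\ref{bigcell}), the lower bound will follow if $|Z_p|\geq(1-\lambda)^{n+1}c_n|U|$ for some $p$. Suppose this is not so. Let $Z_1,\ldots,Z_L$ be the distinct sets among the $Z_p$. The sets $O_i=\{p\in Y:Z_p\subset Z_i\}$ form an open cover of $Y$. Choose $\vartheta$ such that
$$(1-\lambda)\vartheta>1\qquad\mbox{and}\qquad|Z_i|\,\vartheta^{n+1}<c_n|U|\quad\mbox{for all }i.$$

For $\sigma\in U$ and $0\neq G\in R$, let $\nu_\sigma(G)$ be the minimum of $\frac1{n+1}\sum_ie_i/a_i$ over the monomials $t^e$ in the Taylor expansion of $G$ at the point $\sigma\in W$. As $s\to\infty$ we have
$$\dim P(s)=(1+o(1))\,|U|\,s^{n+1}\prod_ia_i,$$
while $\nu_\sigma(G)>\vartheta s$ imposes $(1+o(1))(\vartheta s)^{n+1}\prod_ia_i/c_n$ linear conditions on $G$. We may therefore fix $s$ with $(1-\lambda)\vartheta s>s+C$, and nonzero $G_i\in P(s)$, such that $\nu_\sigma(G_i)>\vartheta s$ for all $\sigma\in Z_i$.

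Let $Q=(N-2L)\vartheta s$, where $N$ is so large that $\lambda Q+C+N(s+C)\leq Q$. By (\ref{bexact}), (\ref{bmult}) and Claim \ref{idem}, the complexes
$$E_k=E\big(\lambda Q+C+k(s+C)\big),\qquad0\leq k\leq N,$$
form a tower. Let $S$, $p$, $\alpha$ be given by Proposition \ref{core}. Any chamber $\sigma\in U$ containing $S$ belongs to $Z_p$, so $\nu_\sigma(G^\alpha)>Q$ by (i) and (ii). Hence $G^\alpha\epsilon_\sigma=0$. For chambers $\sigma\notin U$ we have $\epsilon_\sigma=0$. The image of $G^\alpha\epsilon_S$ in $R_{\{0,\ldots,n\}}$ is therefore
$$\sum_{\sigma\supset S}G^\alpha\epsilon_\sigma=0.$$
By (\ref{bexact}), $G^\alpha\epsilon_S=0$, contradicting (iii).

This proves the lower bound. Each vertex of $\Delta$ lies in at most a fraction $1/(q+1)$ of the chambers, so the value of the limit follows from the next claim.
\enp

\subsection{An Upper Bound}

The following combines the example of \cite{BMN10} with a random placement of the vertices; compare the bound for bounded degree hypergraphs in \cite{FGLNP}.

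\begin{claim}
\label{upper}
For any $n$ and $\epsilon>0$ there is an $\eta>0$ with the following property. If each vertex of a pure $n$-dimensional complex $X$ lies in at most $\eta f_n(X)$ facets, then some affine map $f:X\to\Rea^n$ satisfies $\gamma_f(p)\leq(c_n+\epsilon)f_n(X)$ for all $p$.
\end{claim}

\pf By \cite{BMN10} there are $k$-point sets $P\subset\Rea^n$ such that no point lies in more than $(k/(n+1))^{n+1}+O(k^n)$ of the simplices spanned by $P$. (For $n=1$ any set will do.) Fix such a set with $k$ large. Then any point lies in the convex hull of $n+1$ independent uniform elements of $P$ with probability at most $c_n+\epsilon/2$.

Map the vertices of $X$ to $P$ uniformly and independently. For each multiset of $n+1$ elements of $P$, consider the fraction of the facets that are mapped to it. Its mean is the probability of this multiset under independent sampling. Its variance is at most the probability that two random facets intersect, which is at most $(n+1)\eta$. There are finitely many multisets. So if $\eta$ is small, then for some map these fractions differ from their means by at most $\epsilon/2$ in total.
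\enp

\section{Applications}
\label{appl}

\subsection{Point Selection}

We first state the colored selection lemma in the form considered in \cite{K12,J14}. Its constant is optimal by \cite{BMN10}, already when the measures coincide.

\begin{corollary}
Let $\xi_0,\ldots,\xi_n$ be independent random points in $\Rea^n$ with arbitrary Borel distributions $\mu_0,\ldots,\mu_n$. Then there is a point $p$ such that
$$\Pr\big[\,p\in\conv\{\xi_0,\ldots,\xi_n\}\,\big]\geq c_n .$$
\end{corollary}

\pf For finitely supported measures, apply Theorem \ref{weighted} to the join of the supports, with the masses as weights. In general, approximate each $\mu_i$ weakly by finitely supported measures, and let $p_k$ be the resulting points. By tightness there is a ball that contains all $n+1$ random points with probability greater than $1-c_n$, for every $k$. This ball contains all the $p_k$. The set $\{(p,\xi_0,\ldots,\xi_n):p\in\conv\{\xi_0,\ldots,\xi_n\}\}$ is closed, so any limit point of the $p_k$ is as required.
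\enp

The freedom to vary the weights gives a bound on the ray-shooting depth, a notion studied in \cite{MRS11}. The planar case appears in \cite{FGLNP}.

\begin{corollary}
For any set $P$ of $k\geq n$ points in $\Rea^n$ there is a point $p$ such that every closed ray from $p$ meets $\conv(\rho)$ for at least $c_n\binom kn$ of the $n$-subsets $\rho\subset P$.
\end{corollary}

\noindent
For fixed $n$ this number is $(1-o(1))(k/(n+1))^n$.

\medskip
\pf Suppose not, and let $Y$ be a simplex containing $P$ in its interior. For $u\in Y$, let $O_u$ be the open set of all $p\in Y$ that lie in $\conv(\rho\cup\{u\})$ for fewer than $c_n\binom kn$ sets $\rho$. If $p\neq u$, then $p\in\conv(\rho\cup\{u\})$ iff the ray from $p$ that points away from $u$ meets $\conv(\rho)$. So the sets $O_u$ cover the interior of $Y$ by assumption. The boundary is covered by $O_u$ for any interior $u$.

Choose a finite subcover $\{O_u:u\in V_0\}$ and a subordinate partition of unity $\chi_u$. Let $M$ be the direct sum of the uniform matroid of rank $n$ on $P$ and the uniform matroid of rank $1$ on a disjoint copy of $V_0$. Map $M$ affinely to $Y$. Let $a_v=1$ for $v\in P$ and $a_u=\chi_u+\epsilon$ for $u\in V_0$. For small $\epsilon>0$ the inequality (\ref{wineq}) fails at every point, a contradiction.
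\enp

\subsection{Permanents}
\label{perm}

The following conjecture of van der Waerden was proved by Egorychev \cite{E81} and Falikman \cite{F81}. We show that it is a special case of the bound $\ov(X_{n,m})\geq c_n$.

\begin{corollary}
If $A=(a_{ij})_{i,j=0}^n$ is doubly stochastic, then $\per A\geq c_n$.
\end{corollary}

\pf We may assume that all $a_{ij}$ are positive. Let $V_0,\ldots,V_n$ be the parts of $X_{n,m}$. For $v\in V_i$ and $0\leq j\leq n$, let $\xi_{vj}$ be independent exponential variables of rate $a_{ij}$. For a point $x\in X_{n,m}$ with barycentric coordinates $x_v$, let
$$F_j(x)=\max_v\frac{x_v}{\xi_{vj}},\qquad f(x)=\Big(\log\frac{F_j(x)}{F_0(x)}\Big)_{j=1}^n\in\Rea^n .$$
Given $t\in\Rea_{>0}^{n+1}$, say that $v$ has {\it type $j$} if $t_j/\xi_{vj}\geq t_l/\xi_{vl}$ for all $l$. If $p=f(x)$, take $t_j=1/F_j(x)$. Up to scaling, $t$ depends only on $p$. A vertex attaining the maximum in $F_j(x)$ has type $j$. Thus any facet that covers $p$ contains vertices of all types.

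A vertex of $V_i$ has type $j$ with probability $A(t)_{ij}=a_{ij}t_j/\sum_la_{il}t_l$. By the multivariate Glivenko--Cantelli theorem, the fraction of such vertices in $V_i$ converges to $A(t)_{ij}$ as $m\to\infty$, almost surely and uniformly in $t$. These limits sum to $1$ over $j$, so only an $o(1)$ fraction of the vertices have more than one type. Hence $\gamma_f(p)/m^{n+1}\leq\per A(t)+o(1)$. By the arithmetic-geometric mean inequality,
$$\per A(t)=\per A\cdot\frac{\prod_jt_j}{\prod_i\sum_la_{il}t_l}\leq\per A .$$
The assertion now follows from Theorem \ref{matroid}.
\enp

\section{Concluding Remarks}
\label{conc}

Two cases of the problem are not settled here.
\begin{enumerate}
\item
The proof of Theorem \ref{matroid} needs a ring without zero divisors, and it does not apply to non-representable matroids. We expect the conclusion to hold for them as well.
\begin{conjecture}
Every matroid $M$ of rank $n+1$ satisfies $\ov(M)\geq c_n$.
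\end{conjecture}

\item
Theorem \ref{building} does not cover the buildings of twisted groups. More generally, let $X$ range over $n$-dimensional complexes in which all links of positive dimension, including $X$ itself, have second normalized eigenvalue at most $\mu$. Is it true that $\ov(X)\geq c_n-o(1)$ as $\mu\to0$? A positive answer would include the conjecture above, and would determine the limiting overlap of Ramanujan complexes in their top dimension.
\end{enumerate}

\end{document}
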